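\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\bbT}{\mathbb T}\newcommand{\bbV}{\mathbb V}
\newcommand{\calA}{\mathcal A}\newcommand{\calC}{\mathcal C}\newcommand{\calF}{\mathcal F}
\newcommand{\calI}{\mathcal I}\newcommand{\calN}{\mathcal N}\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}\newcommand{\SH}{\mathcal{SH}}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
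\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}\newcommand{\fm}{\mathfrak m}\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}\newcommand{\sph}{\mathfrak s}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Rel}{Rel}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\im}{im}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Tor}{Tor}

\begin{document}
\title[Relations in the preprojective CoHA]{The relations of the spherical cohomological Hall algebra of a preprojective algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

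\begin{abstract}
For a quiver without edge loops, Yang and Zhao mapped the positive half of the Yangian onto the spherical preprojective cohomological Hall algebra (CoHA) modulo torsion, and proved that the map is an isomorphism in type $ADE$. We study its kernel for every such quiver, over $\Q[\hbar]$. The kernel vanishes if and only if there are no multiple edges. This gives the PBW theorem for the positive half of every simply-laced Kac--Moody Yangian. In the remaining cases we find the weights and degrees of a minimal set of generators of the kernel, and this set is infinite.

For a torus which contains the uniform scaling of the arrows, we give an explicit minimal presentation of the spherical CoHA itself, without localization. As an application, the Kac polynomials are the graded multiplicities of a Lie algebra with explicit generators and relations.
\end{abstract}
\maketitle
\tableofcontents

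\section{Introduction}
Let $Q=(I,H)$ be a quiver without edge loops, with Cartan matrix $(c_{ij})$ and Kac--Moody algebra $\fg_Q$. Yang and Zhao \cite{YZ} defined a Hall multiplication on
\[\calP=\bigoplus_{v\in\N^I}\CH^{G_v\times T}(\mu_v^{-1}(0)),\]
where $\mu_v^{-1}(0)$ is the variety of representations of the preprojective algebra, $T$ is a torus rescaling the arrows, and Chow groups have rational coefficients. Let $\widetilde\calP^{\sph}$ be the subalgebra generated by the components of dimension vectors $e_i$, $i\in I$, with multiplication twisted by the sign of the Euler form. For a particular one-dimensional torus they constructed a surjection
\[\Gamma:Y^+_\hbar(\fg_Q)\twoheadrightarrow\underline{\widetilde\calP}{}^{\sph}\]
onto the quotient of $\widetilde\calP^{\sph}$ by its torsion. Here $Y^+_\hbar(\fg_Q)$ is the $\Q[\hbar]$-algebra defined by Drinfeld's quadratic and Serre relations. Their comparison theorem says that $\Gamma$ is an isomorphism in type $ADE$. (They also adjoin a commutative Cartan factor to both sides, which we omit.)

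The comparison theorem has since been extended in several directions.
\begin{enumerate}
\item In simply-laced affine type, the comparison and the PBW theorem are proved in \cite{YZ2,GRW}. A multi-parameter Yangian is defined in \cite{DPSSV}, and its negative half is identified with the nilpotent CoHA in affine $ADE$ type.
\item For an arbitrary quiver, CoHAs are identified with halves of Maulik--Okounkov Yangians in \cite{BD,SV}. These Yangians are defined by $R$-matrices rather than by Drinfeld's relations.
\item Trigonometric shuffle algebras over a field are presented in \cite{NSS} for generic parameters, and in \cite{Ne} for the parameters of \cite{YZ} with $q$ not a root of unity. In the latter case Negu\c t shows that the Serre relations suffice when all $c_{ij}\geq-1$, and that ``zig-zag'' relations have to be added in general. These results do not apply to the classical limit.
\end{enumerate}
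For general simply-laced quivers, the injectivity of the corresponding map from the Yangian is left open in \cite[\S1.2]{MW}, even with $\hbar$ inverted. In the present paper we treat all quivers without edge loops, and we invert no equivariant parameter.

We use the following notation. Let $R=\CH^T(\mathrm{pt})$, and let $\calF$ be the free $R$-algebra on $x_{i,r}$ ($i\in I$, $r\geq0$), where $x_{i,r}$ has weight $e_i$ and degree $r$. We write
\[x_{i_1,r_1}\cdots x_{i_n,r_n}=z_1^{r_1}\cdots z_n^{r_n}\,x_{i_1}\cdots x_{i_n},\]
and say that $z_k$ has color $i_k$. The ring $\Lambda_v$ of polynomials over $R$ which are symmetric in the variables of each color acts on the weight space $\calF_v$. A \emph{$\Lambda$-ideal} is a weight-graded two-sided ideal stable under these actions. Imposing a relation $\rho\in\calF_v$ will always mean imposing $\Lambda_v\rho$. For example, the Serre relations in all modes are the single relation $(\ad x_{i,0})^{1-c_{ij}}x_{j,0}$.

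\subsection{Comparison with the Yangian}
Let $A_v(q)$ be the Kac polynomial of $Q$, and let $\Exp$ be the plethystic exponential.

\begin{thm}[Theorem \ref{thm:Yangian}]\label{thmA}
The map $\Gamma$ is an isomorphism if and only if $Q$ has no multiple edges. In that case $Y_\hbar^+(\fg_Q)\cong\widetilde\calP^{\sph}$, with no quotient by torsion. This algebra is free over $\Q[\hbar]$, of graded rank
\[\Exp\Big(\frac{1}{1-q}\sum_{v\neq0}A_v(q)X^v\Big).\]
If $Q$ has a multiple edge, then $\Gamma$ is not injective even over $\Q(\hbar)$.
\end{thm}

For $i\neq j$ and $a=-c_{ij}$, call the weight $me_i+ne_j$ \emph{exceptional} if
\[m+n-a\quad\text{and}\quad a-|m-n|\qquad\text{are both at least $2$ and both different from $3$.}\]

\begin{thm}[Theorem \ref{thm:kernel}]\label{thmB}
For every quiver without edge loops, a minimal set of homogeneous generators of the $\Lambda$-ideal $\ker\Gamma$ consists of exactly one element in each exceptional weight. The generator of weight $me_i+ne_j$ has degree
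\[(m-1)(n-1)+1-\big\lfloor (m+n-a)^2/4\big\rfloor .\]
\end{thm}

\begin{remark}
\begin{enumerate}
\item Each generator is determined by its weight and degree, up to a scalar and consequences of the generators of smaller weight. It can therefore be computed from a finite linear system. We do not give a closed formula for it.
\item The zig-zags of \cite{Ne} have weights with $m+n-a$ even. The generators with $m+n-a$ odd, which first occur for $a=5$, have no counterpart there.
\item Theorem \ref{thm:PBW} gives a PBW theorem and the Hilbert series for $\underline{\widetilde\calP}{}^{\sph}$ in all cases. We do not decide whether $Y_\hbar^+(\fg_Q)$ itself is free over $\Q[\hbar]$ when there are multiple edges.
\end{enumerate}
\end{remark}

\subsection{A presentation of the spherical CoHA}\label{subsec:introC}
The exceptional relations come from the special weights which \cite{YZ} gives to parallel arrows. Now let $T$ act on an arrow $h$ and on its opposite with weights $\hbar/2+t_h$ and $\hbar/2-t_h$, where $\hbar$ is not in the $\Q$-span of the $t_h$. This covers the full torus, the two-dimensional torus of \cite{YZ}, and the uniform scaling of all arrows.

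For $i\ne j$, let $H_{ij}$ be the set of arrows joining $i$ and $j$. For $h\in H_{ij}$ put $t_h^{ij}=t_h$ if $h:i\to j$, and $t_h^{ij}=-t_h$ otherwise. Set
\[P(z)=\prod_{h\in H_{ij}}(z-w-t^{ij}_h),\qquad
f_m(z_1,\dots,z_m)=\sum_{k=1}^m\frac{P(z_k)}{\prod_{l\neq k}(z_k-z_l)}.\]
For $1\le m\le 1-c_{ij}$, the divided difference $f_m$ is a polynomial of degree $1-c_{ij}-m$. Define
\begin{align}
\rho_i&=(z_1-z_2-\hbar)\,x_ix_i,\label{eq:rhoi}\\
\rho_{ij}^{(m)}&=\sum_{k=0}^m(-1)^k\binom mk f_m\big(z_1+\tfrac\hbar2,\dots,z_k+\tfrac\hbar2,z_{k+1}-\tfrac\hbar2,\dots,z_m-\tfrac\hbar2\big)\,x_i^k\,x_j\,x_i^{m-k}.\label{eq:rhom}
\end{align}
The variables $z_1,z_2,\dots$ belong to the letters $x_i$ from left to right, and $w$ belongs to $x_j$.

\begin{thm}[Theorem \ref{thm:presentation}]\label{thmC}
For every quiver without edge loops and every torus $T$ as above, $\widetilde\calP^{\sph}$ is the quotient of $\calF$ by the relations $\rho_i$ and $\rho_{ij}^{(m)}$, for $i\neq j$ and $1\le m\le 1-c_{ij}$. Apart from the identity $\rho^{(1)}_{ij}=\pm\rho^{(1)}_{ji}$, none of them is redundant.
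\end{thm}

Remark \ref{rmk:FGL} carries the relations over to the shuffle algebra of any formal group law over a $\Q$-algebra.

\subsection{Kac polynomials}
Let $\fa_Q$ be the Lie algebra over $\Q$ with generators $x_{i,r}$ and relations
\[[x_{i,r},x_{i,s}],\qquad \mathsf h_{1-c_{ij}-m}(z_1-w,\dots,z_m-w)\cdot(\ad x_{i,0})^m x_{j,0}\quad(i\ne j,\ 1\le m\le1-c_{ij}),\]
where $\mathsf h_k$ is the complete symmetric polynomial. As always, the multiples of the relations by color-symmetric polynomials are imposed too.

\begin{thm}[Corollary \ref{cor:Kac}]\label{thmD}
The algebra of Theorem \ref{thmC} is a flat deformation of $U(\fa_Q)$, and
\[\sum_{d\geq0}\dim(\fa_Q)_{v,d}\,q^d=\frac{A_v(q)}{1-q}.\]
\end{thm}

The degree zero part of $\fa_Q$ is the positive part of $\fg_Q$ in its Serre presentation. So the constant term of this identity is Hausel's theorem \cite{Ha}. The BPS Lie algebra of \cite{DHS} also has the Kac polynomials as multiplicities, but its generators are given by intersection cohomology groups.

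\subsection{The method}
The spherical shuffle algebra $\calA$ lies in a second integral form $\calS$, defined by divisibility conditions. We compute $\calS$ using nilpotent orbits (\S\ref{sec:div}). Its classical limit $\calC$ is dual to the vacuum module of a Lie algebra $\fa$ (\S\ref{sec:classical}). A residue pairing is perfect between finite rank quotients of $\calA$ and of $\calS$, and it follows that $\calA$ deforms $U(\fa)$. Minimal relations of $\calA$ then correspond to those conditions defining $\calC$ which are not implied by conditions in fewer variables (\S\ref{sec:PBW}). In \S\ref{sec:CoHA} and \S\ref{sec:Yangian} we decide which conditions these are.

Several ingredients come from earlier work. In the setting of Theorem \ref{thmC}, the algebra $\calS$ was introduced, up to normalization, by Jindal--Negu\c t \cite{JN} and Muthiah--Weekes \cite{MW}. These papers relate its Hilbert series to Kac polynomials and prove spherical generation after localization, so in that setting Theorem \ref{thm:S} is essentially theirs. The proof given here is different and also covers the setting of Theorem \ref{thmB}, where the divisibility conditions are additive forms of those in \cite{Ne}. The residue pairing goes back to \cite{En}, see also \cite{Ne}. Describing duals of vacuum modules by symmetric polynomials, and filtering them by specializations, is the method of Feigin--Stoyanovsky \cite{FS}. For free vertex algebras the duality appears in \cite{DM}, building on \cite{Ro}. The finite rank quotients were suggested by Hausel's formula for quiver varieties \cite{Ha}.

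\subsection*{Summary}
In the following diagram, the vertical maps set all equivariant parameters to zero.
\[
\xymatrix@R=1.4em{
\calF\ar@{->>}[r]^{\Theta}\ar@{->>}[d]&\calA\,\ar@{^{(}->}[r]\ar@{->>}[d]&\calS\,\ar@{^{(}->}[r]\ar@{->>}[d]&\SH\ar@{->>}[d]\\
U(\ff)\ar@{->>}[r]&U(\fa)\ar[r]&\calC\,\ar@{^{(}->}[r]&\ol{\SH}}
\]

\section{The shuffle algebras}\label{sec:shuffle}
In this section we define a family of shuffle algebras containing the two that we need, and recall the residue pairing.

\subsection{Quivers with lengths}
Let $R=R'[\hbar]$, where $R'$ is a polynomial ring over $\Q$ in finitely many variables. These variables and $\hbar$ have degree one. Let $\fm\subset R$ be the ideal they generate. A bar denotes reduction modulo $\fm$. For each arrow $h$ of $Q$, fix a linear form $t_h\in R'$ and an integer $a_h\geq1$, called its \emph{length}. For $i\neq j$ let $\epsilon_{ij}=(-1)^{\#\{h:j\to i\}}$, and put
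\[\zeta_{ii}(x)=\frac{x+\hbar}{x},\qquad\zeta_{ij}(x)=\epsilon_{ij}\prod_{h\in H_{ij}}\big(x-t_h^{ij}-a_h\tfrac\hbar2\big).\]
Then $\zeta_{ji}(-x)=\epsilon_{ij}\prod_{h\in H_{ij}}(x-t_h^{ij}+a_h\frac\hbar2)$. We omit the subscripts of $\zeta(z_k-z_l)$, which are the colors of $z_k$ and $z_l$.

The shuffle algebra is $\SH=\bigoplus_v\SH_v$, where $\SH_v=\Lambda_v$, with product
\[F*G=\sum_BF(z_{B^c})\,G(z_B)\prod_{k\notin B,\ l\in B}\zeta(z_k-z_l).\]
The sum is over the sets $B$ of variables having the weight of $G$. Let $\Theta:\calF\to\SH$ be the homomorphism sending $x_{i,r}$ to $z^r\in\SH_{e_i}$. Thus $\Theta(f\,x_{i_1}\cdots x_{i_n})$ is the sum of $f\prod_{k<l}\zeta(z_k-z_l)$ over all color-preserving permutations of the variables, and $\Theta$ is $\Lambda_v$-linear in weight $v$. Put
\[\calA=\im\Theta,\qquad K=\ker\Theta,\qquad \Rel_v=K_v/(\calF_+K+K\calF_+)_v,\]
where the subscript $+$ denotes the sum of the components of nonzero weight. A family of homogeneous elements generates $K$ as a $\Lambda$-ideal if and only if, for each $v$, its members of weight $v$ generate the $\Lambda_v$-module $\Rel_v$. The ideal $K$ contains the \emph{quadratic relations} $\rho_i$ and
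\[\rho_{ij}=\zeta_{ji}(w-z)\,x_ix_j-\zeta_{ij}(z-w)\,x_jx_i\qquad(i\neq j).\]

\subsection{The two cases of interest}
By \cite{YZ}, push-forward from $\mu_v^{-1}(0)$ to the ambient vector space is a homomorphism from $\calP$ to a shuffle algebra. We twist products by the sign of the Euler form. The twist of \cite{YZ} differs from this one by a coboundary, so it gives an isomorphic algebra.

\begin{example}\label{ex:G}
Let $T$ be as in \S\ref{subsec:introC}, and take all $a_h=1$. Then $\SH$ is the twisted shuffle algebra of \cite{YZ}, and $\Theta$ factors as $\calF\twoheadrightarrow\widetilde\calP^{\sph}\twoheadrightarrow\calA$. Both maps are $\Lambda_v$-linear in weight $v$, by the projection formula.
\end{example}

\begin{example}\label{ex:Y}
To define $\Gamma$, one orients the $a=-c_{ij}$ arrows between $i$ and $j$ in the same direction, and gives them the weights $a\frac\hbar2,(a-2)\frac\hbar2,\dots,(2-a)\frac\hbar2$. By \cite{YZ}, $\underline{\widetilde\calP}{}^{\sph}$ is the spherical subalgebra of the resulting shuffle algebra. For $a\ge1$, its two factors for a pair of variables $z,w$ of colors $i,j$ are, up to sign,
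\[\big(z-w\mp a\tfrac\hbar2\big)\,\gamma(z-w),\qquad\gamma(x)=\prod_{k=1}^{a-1}\big(x+(a-2k)\tfrac\hbar2\big).\]
Replace these arrows by one arrow of length $a$, and take $R=\Q[\hbar]$ and $t_h=0$. Multiplication by the product of all the $\gamma(z-w)$ embeds our $\SH$ in the shuffle algebra of \cite{YZ}, and fixes the generators. Hence $\calA=\underline{\widetilde\calP}{}^{\sph}$. The Yangian $Y_\hbar^+(\fg_Q)$ is the quotient of $\calF$ by the quadratic and Serre relations, and $\Gamma$ is induced by $\Theta$.
\end{example}

\subsection{The residue pairing}
Let $\pi\in\Lambda_v$ be the product of all the variables. It acts on $\calF$ as the endomorphism $x_{i,r}\mapsto x_{i,r+1}$, so $\calF[\pi^{-1}]$ is the free algebra on the $x_{i,r}$ with $r\in\Z$. For a Laurent polynomial $f$ and $F\in\SH_v$, define
\[\langle f\,x_{i_1}\cdots x_{i_n},F\rangle=\Res\frac{f\,F}{\prod_{k<l}\zeta(z_l-z_k)}\in R.\]
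The factor indexed by $k<l$ is expanded in $z_k^{-1}$, with coefficients polynomial in $z_l$, and $\Res$ is the coefficient of $(z_1\cdots z_n)^{-1}$. Different weights are orthogonal, and $\langle gu,F\rangle=\langle u,gF\rangle$ for $g\in\Lambda_v$.

\begin{lemma}\label{lem:pairing}
Let $u,u'\in\calF$, $F\in\SH$, $G\in\SH_+$ and $N\geq0$.
\begin{enumerate}
\item If $F$ annihilates $\calF[\pi^{-1}]$, then $F=0$. The same holds modulo $\fm$.
\item $\langle\pi^{-N}u,\Theta u'\rangle=\langle\pi^{-N}u',\Theta u\rangle$.
\item $\langle\pi^{-N}u,F*(\pi^NG)\rangle=0$.
\item $\langle\pi^{-N}u,F\rangle=0$ if $u$ is in the $\Lambda$-ideal generated by the quadratic relations.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) holds because a nonzero rational function has a nonzero expansion.

For (2), let $u,u'$ be words with coefficients $f,f'$. The left side is a sum over the color-preserving identifications of the variables of the two words. Each term is the residue of
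\[\pi^{-N}ff'\prod\zeta(z_k-z_l)/\zeta(z_l-z_k),\]
where the product is over the pairs such that $z_k$ precedes $z_l$ in both words, and each factor is expanded in $z_k^{-1}$. This description is symmetric in $u,u'$.

For (3), take the term of the shuffle product indexed by $B$, and let $l$ be the last position in $B$. For $k>l$ the factor $\zeta(z_k-z_l)$ cancels, and $\pi^NG$ cancels $z_l^{-N}$. So the expansion has no negative power of $z_l$.

In (4), a quadratic relation in positions $k,k+1$ cancels the pole between $z_k$ and $z_{k+1}$. For $\rho_{ij}$ the two resulting series are equal. For $\rho_i$ the series is antisymmetric in $z_k,z_{k+1}$.
\end{proof}

\section{Divisibility conditions and nilpotent orbits}\label{sec:div}
In this section we describe the saturation $\calS$ of $\calA$ in $\SH$, and its reduction modulo $\fm$.

\subsection{Specialization to strings}
For $m\geq1$ let $[m]=\{\frac{1-m}2,\frac{3-m}2,\dots,\frac{m-1}2\}$. Let $\tau_{m,n}(c)$ be the number of $(r,r')\in[m]\times[n]$ with $r-r'=c$. This function is the sum of the indicator functions of the nested sets $[m+n+1-2k]$, for $1\le k\le\min(m,n)$. Hence
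\begin{equation}\label{eq:delta}
\begin{split}
\delta_a(m,n)&:=\sum_c\min\big(\tau_{m,n}(c+\tfrac a2),\tau_{m,n}(c-\tfrac a2)\big)\\
&=\sum_{k=1}^{\min(m,n)}(m+n+1-2k-a)_+=\max_{0\le t\le\min(m,n)}t(m+n-a-t),
\end{split}
\end{equation}
where $x_+=\max(x,0)$ and $t$ is an integer. Put
\[\delta_{ij}(m,n)=\sum_{h\in H_{ij}}\delta_{a_h}(m,n),\qquad p_{ij}(m,n)=|H_{ij}|\,mn-\delta_{ij}(m,n).\]

A multipartition $\lambda$ of $v$ consists of a partition of each $v^i$. We call its parts \emph{strings}. A string $s$ has a color and a size $m_s$, and we give it a variable $y_s$. Let $W_\lambda$ be the group permuting strings of equal color and size, and let $\Lambda_\lambda=R[y]^{W_\lambda}$. The specialization $\varphi_\lambda:\Lambda_v\to\Lambda_\lambda$ substitutes the values $y_s+r\hbar$, $r\in[m_s]$, for the variables. Define
\begin{equation}\label{eq:g}
g_\lambda=\prod_{h:i\to j}\ \prod_{s,s'}\ \prod_c(y_s-y_{s'}-t_h+c\hbar)^{\min(\tau(c+a_h/2),\,\tau(c-a_h/2))},
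\end{equation}
where $s$ has color $i$, $s'$ has color $j$, and $\tau=\tau_{m_s,m_{s'}}$.

\begin{definition}
Let $\calS_v$ be the set of $F\in\SH_v$ such that $g_\lambda$ divides $\varphi_\lambda(F)$ for all $\lambda$. Let $\calC_v$ be the set of $F\in\ol\SH_v$ such that $\ol g_\lambda$ divides $\ol\varphi_\lambda(F)$ for all $\lambda$.
\end{definition}

Equivalently, $\calC_v$ is defined by the following conditions, for $i\ne j$ and $m,n\ge1$ with $me_i+ne_j\le v$.
\begin{quote}
$(C^{ij}_{m,n})$ When $m$ variables of color $i$ are set to $x$ and $n$ variables of color $j$ are set to $y$, the polynomial $F$ becomes divisible by $(x-y)^{\delta_{ij}(m,n)}$.
\end{quote}

Let $D_v\in\ol\Lambda_v$ be the product of $z-w$ over all arrows $h:i\to j$ and all variables $z,w$ of colors $i,j$. Modulo $\fm$, a polynomial of degree $k$ in $\ol\SH_v$ pairs only with elements of degree $\deg D_v-|v|-k$. We call this number its \emph{dual degree}.

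Let $p(\lambda)$ be the sum of $p_{ij}(m_s,m_{s'})$ over the unordered pairs of strings of different colors $i,j$. Let $\langle\lambda,\lambda\rangle$ be the sum of $\min(m_s,m_{s'})$ over all ordered pairs of strings of the same color. Let $1/b_\lambda(q)$ be the Hilbert series of $\ol\Lambda_\lambda$.

\begin{theorem}\label{thm:S}
\begin{enumerate}
\item We have $\calS=\SH\cap(\calA\otimes_R\Frac R)$. In particular, $\calS$ is a subalgebra containing $\calA$.
\item Reduction induces an isomorphism $\calS/\fm\calS\cong\calC$.
\item The Hilbert series of $\calC$ with respect to the dual degree is
\[\Phi(q,X)=\sum_v\sum_{\lambda\vdash v}\frac{q^{p(\lambda)-\langle\lambda,\lambda\rangle}}{b_\lambda(q^{-1})}X^v .\]
\end{enumerate}
\end{theorem}
The proof occupies the rest of this section.

\subsection{Classes supported over the nilpotent cone}
We use the equivariant Chow groups of \cite{EG}, with rational coefficients, and write $e(\cdot)$ for Euler classes. Fix an $I$-graded complex vector space $V$ of dimension $v$. Let $G=\prod_i\GL(V^i)$, and let $\calN\subset\fg$ be the nilpotent cone in its Lie algebra. Choose a torus $\bbT$ with $\CH^{\bbT}(\mathrm{pt})=R$, such that $\hbar/2$ and all $t_h$ are characters. Let $\bbT$ act on $\fg$ with weight $\hbar$.

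For a multipartition $\lambda$, write $V=\bigoplus_sV_s$, where $V_s$ has a basis $b_{s,r}$, $r\in[m_s]$. Define $\omega_\lambda\in\calN$ by $\omega_\lambda b_{s,r}=b_{s,r-1}$, and let $O_\lambda$ be its orbit. We order the multipartitions totally, so that $O_\mu$ lies in the closure of $O_\lambda$ only if $\mu\le\lambda$. For the smallest one, $\varphi_\lambda$ is the identity.

The stabilizer $G_\lambda$ of $\omega_\lambda$ in $G\times\bbT$ is connected, with Weyl group $W_\lambda$. It has a maximal torus $T_\lambda$ which acts on $b_{s,r}$ with weight $y_s+r\hbar$. Restriction from $G\times\bbT$ to $T_\lambda$ is therefore $\varphi_\lambda$.

Consider the normal space $\fg/[\fg,\omega_\lambda]$. A string $s$ contributes the weights $\hbar,2\hbar,\dots,m_s\hbar$. An ordered pair $s\neq s'$ of the same color contributes $\min(m_s,m_{s'})$ weights of the form $y_s-y_{s'}+c\hbar$. So its Euler class is $\hbar^{|v|}\nu_\lambda$, where $\nu_\lambda\in\Lambda_\lambda$ has degree $\langle\lambda,\lambda\rangle-|v|$ and $\ol\nu_\lambda\ne0$. The polynomials $\nu_\lambda$ and $g_\lambda$ are coprime, and so are their reductions.

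Let $M$ be a representation of $G\times\bbT$, and $Z\subset\calN\times M$ a closed invariant subset. Let $Z_\lambda\subset M$ be its fiber over $\omega_\lambda$. Denote by $\calI(Z)$ the image of
\[\CH^{G\times\bbT}(Z)\to\CH^{G\times\bbT}(\fg\times M)=\Lambda_v.\]

\begin{lemma}\label{lem:support}
Let $L$ denote a $T_\lambda$-stable linear subspace of $M$.
\begin{enumerate}
\item If $Z_\lambda\subset L$, then $e(M/L)$ divides every element of $\varphi_\lambda(\calI(Z))$.
\item Suppose $b\in\Lambda_\lambda$ lies in the ideal of $R[y]$ generated by the $e(M/L)$ with $L\subset Z_\lambda$. Then there is $\xi\in\calI(Z)$ with $\varphi_\lambda(\xi)=\hbar^{|v|}\nu_\lambda b$ and $\varphi_\mu(\xi)=0$ for all $\mu>\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use the refined Gysin pullback along $\{\omega_\lambda\}\subset\fg$. It shows that the elements of $\varphi_\lambda(\calI(Z))$ are pushed forward from $Z_\lambda$, hence from $L$.

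In (2), $b$ is the push-forward of a class in $\CH^{T_\lambda}(Z_\lambda)$. Averaging over $W_\lambda$, we may take this class in
\[\CH^{T_\lambda}(Z_\lambda)^{W_\lambda}=\CH^{G_\lambda}(Z_\lambda)=\CH^{G\times\bbT}\big(Z\cap(O_\lambda\times M)\big).\]
Extend it to the part of $Z$ lying over the closure of $O_\lambda$, and let $\xi$ be the push-forward of the extension. Then $\xi$ restricts to zero over $O_\mu$ for $\mu>\lambda$. Its restriction over $O_\lambda$ is given by the self-intersection formula.
\end{proof}

We now specify $M$. Writing $(\chi)$ for the twist by a character of $\bbT$, put
\[E=\bigoplus_{h:i\to j}\Hom(V^j,V^i)\big(-t_h-a_h\tfrac\hbar2\big),\qquad
E'=\bigoplus_{h:i\to j}\Hom(V^j,V^i)\big(-t_h+a_h\tfrac\hbar2\big),\]
and $M=E\oplus E'^*$. A point of $\fg\times M$ is a collection of linear maps between the $V^i$. Let $Z^{\mathrm{nil}}$ be the set of collections which are strictly triangular with respect to some complete $I$-graded flag.

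\begin{lemma}\label{lem:flags}
We have $\calI(Z^{\mathrm{nil}})=\hbar^{|v|}\calA_v$ and $\calI(\calN\times M)=\hbar^{|v|}\Lambda_v$.
\end{lemma}
\begin{proof}
Given a word $i_1\cdots i_n$, order a homogeneous basis of $V$ accordingly. Take the subspace of $\fg\times M$ on which all maps send each basis vector into the span of the later ones. It defines a vector bundle over the flag variety of $G$, which maps properly to $\fg\times M$. By the localization formula, the push-forward of $f\in R[z_1,\dots,z_n]$ from this bundle is $\pm\hbar^{n}\Theta(f\,x_{i_1}\cdots x_{i_n})$. The bundles for all words cover $Z^{\mathrm{nil}}$, and a proper surjection is surjective on rational Chow groups. This proves the first equality.

By homotopy invariance we may assume $M=0$ in the second. It then follows from the first equality for the quiver without arrows. For that quiver $\calA_v=\Lambda_v$, because $\Theta(x_{i,0}^m)=m!$.
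\end{proof}

\begin{lemma}\label{lem:triangular}
If $F\in\Lambda_v$ and $\varphi_\mu(F)=0$ for all $\mu>\lambda$, then $\nu_\lambda$ divides $\varphi_\lambda(F)$. The same holds for $\ol\Lambda_v$, $\ol\varphi_\mu$ and $\ol\nu_\lambda$.
\end{lemma}
\begin{proof}
Apply the construction of Lemma \ref{lem:support}(2) to $Z=\calN$ and the zero representation, with $b$ running over an $R$-basis of $\Lambda_\mu=\CH^{G\times\bbT}(O_\mu)$. Dividing by $\hbar^{|v|}$, we get $R$-linear maps $U_\mu:\Lambda_\mu\to\Lambda_v$ with $\varphi_\mu U_\mu(b)=\nu_\mu b$ and $\varphi_{\mu'}U_\mu=0$ for $\mu'>\mu$. By the localization sequence and Lemma \ref{lem:flags}, every $F$ can be written as $\sum_\mu U_\mu(b_\mu)$.

If $\mu$ is the largest index with $b_\mu\neq0$, then $\varphi_\mu(F)=\nu_\mu b_\mu\ne0$. Under our hypothesis $\mu\le\lambda$, and so $\varphi_\lambda(F)=\nu_\lambda b_\lambda$. Since $\ol\nu_\mu\ne0$, the argument also applies modulo $\fm$.
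\end{proof}

\subsection{Proof of Theorem \ref{thm:S}}
For $\omega\in\fg$ consider the map
\[\psi_\omega=\bigoplus_h(\ad\omega)^{a_h}:E\to E',\]
which depends equivariantly on $\omega$. For $\omega=\omega_\lambda$ it preserves the summands $\Hom(V_{s'},V_s)$. On such a summand, the weight $y_s-y_{s'}-t_h+c\hbar$ has multiplicity $\tau(c+a_h/2)$ in $E$ and $\tau(c-a_h/2)$ in $E'$. Moreover $\ad\omega_\lambda$ is the lowering operator of a tensor product of two irreducible $\mathfrak{sl}_2$-modules, so its powers have maximal rank between weight spaces. Therefore
\begin{equation}\label{eq:Lefschetz}
e(E/\ker\psi_{\omega_\lambda})=g_\lambda .
\end{equation}

\subsubsection{A basis of $\calS$}
Let $Z=\{(\omega,\alpha,\beta)\in\calN\times E\times E'^*\mid\psi_\omega(\alpha)=0\}$. Lemma \ref{lem:flags}, Lemma \ref{lem:support}(1) and \eqref{eq:Lefschetz} give $\hbar^{-|v|}\calI(Z)\subset\calS_v$. Let $b$ run over a homogeneous basis of $\Q[y]^{W_\lambda}$. By Lemma \ref{lem:support}(2), there are homogeneous elements $F_{\lambda,b}\in\calS_v$ with
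\begin{equation}\label{eq:basis}
\varphi_\lambda(F_{\lambda,b})=\nu_\lambda g_\lambda b,\qquad\varphi_\mu(F_{\lambda,b})=0\quad(\mu>\lambda).
\end{equation}
If $F\in\calS_v$ is killed by all $\varphi_\mu$ with $\mu>\lambda$, then $\varphi_\lambda(F)\in\nu_\lambda g_\lambda\Lambda_\lambda$, by Lemma \ref{lem:triangular} and coprimality. Descending induction on $\lambda$ now shows that the $F_{\lambda,b}$ form an $R$-basis of $\calS_v$. The same argument shows that their reductions form a basis of $\calC_v$. This proves (2). Since $\deg g_\lambda=\deg D_v-p(\lambda)$, it also proves (3).

\subsubsection{The inclusion $\calA\subset\calS$}
A term of $\Theta(f\,x_{i_1}\cdots x_{i_n})$ corresponds to an ordering of the variables. After applying $\varphi_\lambda$, this is an ordering of the basis $b_{s,r}$. The denominator of the term specializes to a nonzero polynomial coprime to $g_\lambda$. Since $\zeta_{ii}(-\hbar)=0$, the term vanishes unless $b_{s,r}$ always precedes $b_{s,r-1}$.

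Assume this is so. Let $E_+\subset E$ and $E'_+\subset E'$ be spanned by the matrix units which send a basis vector to a later one. The factors $\zeta_{ij}$ with $i\ne j$ have product $\pm e(E/E_+)\,e(E'_+)$. We have $\psi_{\omega_\lambda}(E_+)\subset E'_+$. So in each weight, the rank of $\psi_{\omega_\lambda}$ is at most the multiplicity of that weight in $E/E_+\oplus E'_+$. By \eqref{eq:Lefschetz}, $g_\lambda$ divides the numerator of the term.

\subsubsection{Generation after localization}
For a total order $\prec$ on the strings of $\lambda$, let $L_\prec\subset M$ consist of the maps sending each $V_s$ into $\bigoplus_{s\prec s'}V_{s'}$. Then $L_\prec\subset Z^{\mathrm{nil}}_\lambda$. Up to sign, $e(M/L_\prec)$ is the product \eqref{eq:g}, with exponent $\tau(c+a_h/2)$ if $s\prec s'$ and $\tau(c-a_h/2)$ if $s'\prec s$. The first exponent exceeds the second only if $c<0$, and the second exceeds the first only if $c>0$. Thus $e(M/L_\prec)=\pm g_\lambda P_\prec$, where $P_\prec$ is a product of factors
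\[y_s-y_{s'}\pm t_h-c\hbar\qquad\text{with $s\prec s'$ and $c>0$}.\]

The $P_\prec$ have no common zero over an algebraic closure $\mathbb K$ of $\Frac R$. Indeed, choose a $\Q$-linear map $\ell:\mathbb K\to\Q$ with $\ell(\hbar)=1$ and $\ell(t_h)=0$ for all $h$. Given a point $y$, order the strings so that $\ell(y_s)$ is nondecreasing. Then $\ell$ is negative on each factor of $P_\prec(y)$.

By the Nullstellensatz, the ideal generated by the $P_\prec$ contains a nonzero element of $R$. Lemmas \ref{lem:support}(2) and \ref{lem:flags} now give elements of $\calA_v\otimes\Frac R$ satisfying \eqref{eq:basis}. As before, they span $\calS_v\otimes\Frac R$. Finally, $\SH/\calS$ has no $R$-torsion, because no irreducible factor of $g_\lambda$ lies in $R$. This proves (1).\qed

\section{The classical limit}\label{sec:classical}
In this section we work modulo $\fm$, and identify $\calC$ with the dual of a vacuum module.

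\subsection{Vacuum modules}
Let $\ff$ be the free Lie algebra on the $x_{i,r}$, $r\geq0$, so that $\ol\calF=U(\ff)$. The pairing becomes
\[\langle f\,x_{i_1}\cdots x_{i_n},F\rangle=\Res(fF/D_v).\]
In terms of the functions $F/D_v$, the shuffle product is a plain sum over shuffles. Hence $\langle u,F*G\rangle=\langle\Delta u,F\otimes G\rangle$, where $\Delta$ is the coproduct for which all $x_{i,r}$ are primitive.

The power sums in the variables of one color act on $\ol\calF$ by derivations preserving $\ff$. So $\ff_v$ is a $\ol\Lambda_v$-module. The operator $\partial=\sum_k\partial/\partial z_k$ is the derivation $x_{i,r}\mapsto rx_{i,r-1}$, and $\langle\partial u,F\rangle=-\langle u,\partial F\rangle$. The space $\calC_v$ is stable under $\ol\Lambda_v$ and $\partial$. Let $\theta\in\ol\Lambda_v$ be the mean of all the variables. Then $\ol\Lambda_v=\Q[\theta]\otimes\ol\Lambda_v^{\,\partial}$, where a superscript $\partial$ denotes the kernel of $\partial$.

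Call an ideal $\fj\subset\ff$ \emph{admissible} if it is graded by weight and degree, is stable under $\partial$ and the $\ol\Lambda_v$, and contains the reductions of the quadratic relations.

\begin{lemma}\label{lem:finite}
Let $\fj$ be admissible and $\fb=\ff/\fj$. Then $\fb_v^\partial$ is finite dimensional, and
\[\fb_v=\Q[\theta]\otimes\fb_v^\partial,\qquad\fb_v[\pi^{-1}]=\Q[\theta^{\pm1}]\otimes\fb_v^\partial.\]
\end{lemma}
\begin{proof}
The space $\fb_v$ is spanned by the images of the $\ol\Lambda_v$-linear maps
\[z_1^{r_1}\cdots z_n^{r_n}\mapsto[x_{i_1,r_1},[x_{i_2,r_2},\dots,x_{i_n,r_n}]\cdots].\]
Each of them kills an ideal whose zero set is the line $z_1=\dots=z_n$. Indeed, by induction it kills a power of the ideal of $z_2=\dots=z_n$. By the Leibniz rule and the quadratic relations, it also kills all multiples of some power of $\prod_{l>1}(z_1-z_l)$. Hence $\fb_v$ is finitely generated over $\Q[\theta]$.

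The first decomposition holds because $[\partial,\theta]=1$ and $\partial$ is locally nilpotent. It follows that $\dim\fb_v^\partial<\infty$. The second holds because $\pi-\theta^n$ acts nilpotently.
\end{proof}

In particular $\fb$ is a subalgebra of $\widehat\fb=\fb[\pi^{-1}]$. Define the \emph{vacuum module}
\[\bbV(\fj)=U(\widehat\fb)/U(\widehat\fb)\fb.\]
By the PBW theorem it is isomorphic to $\Sym(\widehat\fb/\fb)$ as a graded coalgebra. Its space of primitive elements is therefore $\widehat\fb/\fb$. In each weight, its graded pieces are finite dimensional and vanish in large degree. The operators in $\ol\Lambda_v$ and $\partial$ act on $\bbV(\fj)_v$.

Let $\calC(\fj)\subset\ol\SH$ be the annihilator of the two-sided ideal of $\ol\calF[\pi^{-1}]$ generated by $\fj[\pi^{-1}]$.

\begin{lemma}\label{lem:dual}
The pairing identifies $\calC(\fj)$ with the graded dual of $\bbV(\fj)$.
\end{lemma}
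\begin{proof}
The expansion of $F/D_v$ has no negative power of $z_n$. So $F$ annihilates every monomial whose last letter is $x_{i,r}$ with $r\geq0$. With Lemma \ref{lem:pairing}(1), this embeds $\calC(\fj)$ in the graded dual.

Conversely, let $\chi$ be a homogeneous functional on $\bbV(\fj)_v$. For a word $\mathbf i$, put
\[G_{\mathbf i}=\sum_{r\in\Z^n}\chi(x_{i_1,r_1}\cdots x_{i_n,r_n})\,z_1^{-r_1-1}\cdots z_n^{-r_n-1}.\]
By the quadratic relations, $D_vG_{\mathbf i}$ does not change when two adjacent letters are exchanged together with their variables. So these products are all equal to one color-symmetric series $F$. It has no negative power of the last variable, hence of any variable. Being homogeneous, it is a polynomial.

Degrees are bounded above in each weight space of $\bbV(\fj)$, and $\sum r_k$ is fixed. So each $r_1+\dots+r_k$ is bounded below on the support of $G_{\mathbf i}$. Thus $G_{\mathbf i}$ lies in the field $\Q(\!(z_n^{-1})\!)\cdots(\!(z_1^{-1})\!)$, where it equals $F/D_v$. This means that $\chi=\langle\cdot,F\rangle$.
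\end{proof}

For $v'\le v$, regard $F\in\ol\SH_v$ as a polynomial in a set of variables of weight $v-v'$. Its coefficients lie in $\ol\SH_{v'}$. We call them the \emph{$v'$-coefficients} of $F$.

\begin{lemma}\label{lem:local}
Let $\fu\subset\ol\calF_{v'}[\pi^{-1}]$ be a $\ol\Lambda_{v'}[\pi^{-1}]$-submodule. Then $F$ annihilates the two-sided ideal generated by $\fu$ if and only if its $v'$-coefficients annihilate $\fu$.
\end{lemma}
\begin{proof}
Place an element of $\fu$ in a block of consecutive positions of a word. Expand $D_{v'}/D_v$ as a series in the variables outside the block. Its coefficients lie in $\ol\Lambda_{v'}[\pi^{-1}]$, which proves sufficiency. For necessity, note that the ideal is stable under multiplying such an element by $D_v/D_{v'}$ and by Laurent monomials in the outside variables. Pairing these multiples with $F$ extracts its $v'$-coefficients.
\end{proof}

\subsection{The Lie algebra $\fa$}
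Define
\[\fk_v=\{u\in\ff_v\mid\langle\pi^{-N}u,\calC_v\rangle=0\text{ for all }N\geq0\}.\]
This space is stable under $\ol\Lambda_v$ and $\partial$. The $v'$-coefficients of an element of $\calC_v$ lie in $\calC_{v'}$. By Lemmas \ref{lem:local} and \ref{lem:pairing}(4), $\fk=\bigoplus_v\fk_v$ is therefore an admissible ideal, and $\calC\subset\calC(\fk)$. Put $\fa=\ff/\fk$ and $\bbV=\bbV(\fk)$.

\begin{prop}\label{prop:C}
We have $\calC=\calC(\fk)$. If $\mathsf A_v(q)$ is the graded dimension of $\fa_v^\partial$, then
\begin{equation}\label{eq:char}
\Phi(q,X)=\Exp\Big(\frac1{q-1}\sum_{v\ne0}\mathsf A_v(q)X^v\Big).
\end{equation}
\end{prop}
\begin{proof}
We show by induction on $v$ that the annihilator $J$ of $\calC_v$ in $\bbV_v$ is zero. The space $\calC$ is a subalgebra by Theorem \ref{thm:S}, and it is dual to $\bbV$ in smaller weights. So $J$ consists of primitive elements:
\[J\subset\big(\Q[\theta^{\pm1}]/\Q[\theta]\big)\otimes\fa_v^\partial.\]
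Moreover $J$ is stable under $\ol\Lambda_v$ and $\partial$. If $J\ne0$, multiplying by a power of $\theta$ gives an element $\theta^{-1}u\in J$ with $0\ne u\in\fa_v^\partial$. Applying $\partial$ and $\ol\Lambda_v$, we find that $J$ contains the classes of all $\pi^{-N}u$. Then $u=0$ by the definition of $\fk$, a contradiction.

The formula follows from Theorem \ref{thm:S}(3) and $\bbV\cong\Sym(\widehat\fa/\fa)$.
\end{proof}

Let $\bbV_N\subset\bbV$ be the image of $\pi^{-N}\ol\calF$. By the PBW theorem, $u\mapsto\pi^{-N}u$ induces an isomorphism
\begin{equation}\label{eq:VN}
U(\fa)/U(\fa)(\pi^N\fa)\cong\bbV_N .
\end{equation}
In particular, the weight spaces of $\bbV_N$ are finite dimensional.

\begin{prop}\label{prop:VN}
The pairing between $\bbV_N$ and $\calC/(\calC*\pi^N\calC_+)$ is perfect in each weight.
\end{prop}
\begin{proof}
The automorphism $\pi^N$ of $\widehat\fa$ maps $\fa$ into itself, so it acts on $\bbV$. The annihilator of $\calC*\pi^N\calC_+$ in $\bbV$ is the set of $\xi$ with $(1\otimes\pi^N)\Delta\xi=\xi\otimes1$. We must show that this set is $\bbV_N$.

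Choose graded subspaces with $\pi^{-N}\fa=\fc_1\oplus\fa$ and $\widehat\fa=\fc_2\oplus\pi^{-N}\fa$. Symmetrization followed by multiplication is a coalgebra isomorphism $\Sym\fc_2\otimes\Sym\fc_1\cong\bbV$, under which $\bbV_N=\Sym\fc_1$. Let $\pr_k:\bbV\to\Sym\fc_k$ be the projection given by the counit of the other factor.

We have $\pi^N\fc_1\subset\fa$, and $\pi^N\fc_2$ is a complement of $\fa$. So $\pi^N$ is the composition of $\pr_2$ with an injection, and the condition on $\xi$ reads $(1\otimes\pr_2)\Delta\xi=\xi\otimes1$. Elements of $\Sym\fc_1$ satisfy it. Conversely, it implies $(\pr_1\otimes\pr_2)\Delta\xi=\pr_1\xi\otimes1$. Since $(\pr_1\otimes\pr_2)\Delta$ is the exchange of the two tensor factors, $\xi\in\Sym\fc_1$.
\end{proof}

\section{The PBW theorem and minimal relations}\label{sec:PBW}
In this section we lift Proposition \ref{prop:VN} to $R$, and then compute the modules $\Rel_v$.

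\subsection{The PBW theorem}
Let $(\fk)\subset\ol\calF$ be the two-sided ideal generated by $\fk$.

\begin{theorem}\label{thm:PBW}
Reduction induces an isomorphism $K/\fm K\cong(\fk)$. The algebra $\calA$ is free over $R$, and $\calA/\fm\calA=U(\fa)$. The graded dimension of $\fa_v$ is $\mathsf A_v(q)/(1-q)$, where the polynomials $\mathsf A_v$ are determined by \eqref{eq:char}.
\end{theorem}
\begin{proof}
Fix $v$, and put
\[K^{(N)}=\{u\in\calF_v\mid\langle\pi^{-N}u,\calS_v\rangle=0\}.\]
These graded submodules decrease with $N$, since $\pi\calS_v\subset\calS_v$. By Theorem \ref{thm:S}(1), we may replace $\calS_v$ by $\calA_v$ in the definition. Lemma \ref{lem:pairing}(1) and (2) then give $\bigcap_NK^{(N)}=K_v$. The graded pieces of $\calF_v$ are finite dimensional over $\Q$. So for each $d$, the modules $K^{(N)}$ and $K_v$ agree in degrees $\le d$ once $N$ is large.

Fix $N$, and consider the graded $R$-module $\calS_v/(\calS*\pi^N\calS_+)_v$. By Theorem \ref{thm:S}(2) and Proposition \ref{prop:VN}, its reduction is dual to $(\bbV_N)_v$. Choose homogeneous $F_1,\dots,F_r\in\calS_v$ lifting a basis of the reduction. They generate the module, by the graded Nakayama lemma. By Lemma \ref{lem:pairing}(3), $K^{(N)}$ is therefore the common kernel of the $r$ functionals $u\mapsto\langle\pi^{-N}u,F_l\rangle$.

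Choose homogeneous $u_1,\dots,u_r\in\calF_v$ with $\langle\pi^{-N}u_k,F_l\rangle\equiv\delta_{kl}$ modulo $\fm$. The determinant of this matrix is homogeneous and congruent to $1$, so it equals $1$. Hence
\[\calF_v=K^{(N)}\oplus Ru_1\oplus\dots\oplus Ru_r.\]
It follows that $K^{(N)}\cap\fm\calF_v=\fm K^{(N)}$, and that the reduction of $K^{(N)}$ is the kernel of $\ol\calF_v\to\bbV_N$. By \eqref{eq:VN}, this kernel agrees with $(\fk)_v$ in degrees less than $N$.

Letting $N$ grow, we obtain $K\cap\fm\calF=\fm K$ and $K/\fm K=(\fk)$. Thus $\calA/\fm\calA=U(\fa)$ and $\Tor_1^R(\calA,\Q)=0$. Since $\calA$ is nonnegatively graded, it is free. The last assertion follows from Lemma \ref{lem:finite}.
\end{proof}

\subsection{Minimal relations}
Call the condition $(C^{ij}_{m,n})$ \emph{essential} if some element of $\ol\SH_{me_i+ne_j}$ violates it, while satisfying all the other conditions $(C^{ij}_{m',n'})$ with $m'\le m$ and $n'\le n$.

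\begin{theorem}\label{thm:relations}
The module $\Rel_v$ vanishes for $|v|=1$, and is generated by the quadratic relation for $|v|=2$. For $|v|\geq3$, it is nonzero if and only if $v=me_i+ne_j$ with $i\ne j$, $m,n\ge1$, and $(C^{ij}_{m,n})$ is essential. In that case it is a cyclic $\Lambda_v$-module, generated in degree
\[p_{ij}(m,n)+2-m-n.\]
\end{theorem}
\begin{proof}
The case $|v|=1$ is clear. Let $\fk'\subset\fk$ be the admissible ideal generated by the quadratic relations and the $\fk_{v'}$ with $|v'|<|v|$. Put $\fr=\fk_v/\fk'_v$, so that $\fr=\Q[\theta]\otimes\fr^\partial$. The two quotients of $\ff$ agree in smaller weights. By the PBW theorem, the kernel of $\bbV(\fk')_v\to\bbV_v$ is therefore $\fr[\pi^{-1}]/\fr$. Lemma \ref{lem:dual} and Proposition \ref{prop:C} give a graded duality of $\ol\Lambda_v$-modules between
\begin{equation}\label{eq:duality}
\big(\Q[\theta^{\pm1}]/\Q[\theta]\big)\otimes\fr^\partial\qquad\text{and}\qquad\calC(\fk')_v/\calC_v .
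\end{equation}

If $|v|=2$, then $\calC_v=\ol\SH_v$, because $\delta_a(1,1)=0$. So $\fr=0$, and the claim follows from Theorem \ref{thm:PBW} and Nakayama's lemma.

Let $|v|\geq3$. Theorem \ref{thm:PBW} gives $\Rel_v/\fm\Rel_v=(\fk)_v/(\fk')_v$. This quotient is $\fr$, since $\ff\cap(\fk')=\fk'$. By Lemma \ref{lem:local}, $\calC(\fk')_v$ is defined by the conditions $(C^{ij}_{m,n})$ with $me_i+ne_j\neq v$. This proves the criterion for vanishing.

Now let $v=me_i+ne_j$ and $\delta=\delta_{ij}(m,n)$. Set all variables of color $i$ to $x$, and all variables of color $j$ to $y$. This maps $\ol\Lambda_v$ onto $\Q[x,y]$, and $\ol\Lambda_v^{\,\partial}$ onto $\Q[x-y]$. It identifies $\calC(\fk')_v/\calC_v$ with a graded $\partial$-stable ideal of $\Q[x,y]/(x-y)^\delta$. Such an ideal is generated by $(x-y)^{k}$ for some $k\le\delta$.

In \eqref{eq:duality}, the kernel $\theta^{-1}\fr^\partial$ of $\theta$ on the left is dual to the cokernel of $\theta$ on the right. This cokernel is $(x-y)^k\Q[x-y]/(x-y)^\delta$. If $k<\delta$, its dual is a cyclic $\Q[x-y]$-module, generated by the functional dual to $(x-y)^{\delta-1}$. So $\fr$ is cyclic, and the degree $d$ of its generator satisfies
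\[d-1=\deg D_v-(m+n)-(\delta-1).\]
Nakayama's lemma completes the proof.
\end{proof}

\section{A presentation of the preprojective CoHA}\label{sec:CoHA}
In this section we are in the setting of Example \ref{ex:G}. For $i\ne j$ and $a=-c_{ij}$, we have $p_{ij}(m,n)=a\min(m,n)$.

\subsection{The relations in the shuffle algebra}

\begin{lemma}\label{lem:rho}
We have $\Theta(\rho^{(m)}_{ij})=0$.
\end{lemma}
\begin{proof}
Note that $\zeta_{ij}(z-w)=\epsilon_{ij}P(z-\frac\hbar2)$ and $\zeta_{ji}(w-z)=\epsilon_{ij}P(z+\frac\hbar2)$. For $B\subset\{1,\dots,m\}$, let $z^B$ have coordinates $z_k+\frac\hbar2$ for $k\in B$, and $z_k-\frac\hbar2$ for $k\notin B$. If $\mathsf V$ is the Vandermonde determinant, then
\[\prod_{k\in B,\ l\notin B}\zeta_{ii}(z_k-z_l)=\mathsf V(z^B)/\mathsf V(z).\]
Using $\Theta(x_{i,0}^k)=k!$, we get
\[\Theta(\rho_{ij}^{(m)})=\pm\, m!\,\frac{\prod_kP(z_k+\frac\hbar2)P(z_k-\frac\hbar2)}{\mathsf V(z)}\sum_B(-1)^{|B|}\Psi(z^B),\qquad\Psi=\frac{f_m\mathsf V}{\prod_kP(z_k)}.\]
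The $k$-th summand of $f_m$ contributes to $\Psi$ a function which does not depend on $z_k$. Its alternating sum over $B$ is zero.
\end{proof}

\begin{prop}\label{prop:K}
The elements $\rho_i$ and $\rho_{ij}^{(m)}$, $1\le m\le1-c_{ij}$, generate $K$ as a $\Lambda$-ideal. They form a minimal set of generators once $\rho^{(1)}_{ij}$ and $\pm\rho_{ji}^{(1)}$ are identified.
\end{prop}
\begin{proof}
We apply Theorem \ref{thm:relations}. Since $\rho^{(1)}_{ij}=\pm\rho_{ij}$, it remains to consider $v=me_i+ne_j$ with $m\geq n\ge1$ and $m\ge2$.

Suppose $n\geq2$. Set the variables of color $i$ to $x$, and call the others $w_1,\dots,w_n$. The condition $(C^{ij}_{m,1})$ gives divisibility by $\prod_l(x-w_l)^{a(m-1)}$. As $\delta_{ij}(m,n)=an(m-1)$, the condition $(C^{ij}_{m,n})$ is not essential.

Suppose $n=1$. Then $\Rel_v$ is zero, or cyclic and generated in degree $a+1-m$. Since $\calF$ has no elements of negative degree, $\Rel_v=0$ for $m>a+1$. For $m\le a+1$ the element $\rho_{ij}^{(m)}$ has degree $a+1-m$, so it suffices to show that its class is nonzero.

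By induction, the relations of smaller weight are generated by $\rho_i$ and the $\rho^{(m')}_{ij}$ with $m'<m$. The latter have degree greater than $a+1-m$. If the class were zero, $\rho_{ij}^{(m)}$ would thus lie in the $\Lambda$-ideal generated by $\rho_i$. Modulo $\fm$, the coefficient of $x_i^mx_j$ in an element of that ideal has zero symmetrization in $z_1,\dots,z_m$. But for $\rho_{ij}^{(m)}$ this coefficient is $\pm\mathsf h_{a+1-m}(z_1-w,\dots,z_m-w)$.
\end{proof}

\subsection{The relations in the CoHA}

\begin{lemma}\label{lem:inj}
The push-forward $\calP_v\to\SH_v$ is injective for $v=2e_i$ and for $v=me_i+e_j$, $i\neq j$.
\end{lemma}
\begin{proof}
For $v=2e_i$ the representation space is a point. For $v=me_i+e_j$, put $V=V^i$ and $W=\bigoplus_{h\in H_{ij}}V^j$. After changing some signs, $\mu_v^{-1}(0)$ is the set of pairs $\alpha:V\to W$, $\beta:W\to V$ with $\beta\alpha=0$. We twist the summands of $W$ so that $\alpha$ has weight $0$ and $\beta$ has weight $\hbar$.

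Let $X_k\subset\Hom(V,W)$ be the locus of rank $k$, and let $Z_k$ be the part of $\mu_v^{-1}(0)$ over it. Then $Z_k$ is a vector bundle over $X_k$. Its normal bundle in the space of all pairs has Euler class
\[e_k=e\big(\Hom(\ker\alpha,\coker\alpha)\big)\cdot e\big(\Hom(\im\alpha,V)(\hbar)\big).\]
Let $u_1,\dots,u_{m-k}$ be the Chern roots of $\ker\alpha$. The map $\alpha\mapsto\im\alpha$ gives
\[\CH^{G_v\times T}(Z_k)=\CH^{\GL(V^j)\times T}(\Gr(k,W))[u_1,\dots,u_{m-k}]^{\mathfrak S_{m-k}},\]
which is free of finite rank over $R[w][u]^{\mathfrak S_{m-k}}$.

Set the variables of $R'$ to zero. Then all weights of $W$ become equal, say to $w'$. Modulo nilpotents, $e_k$ becomes
\[\hbar^{k^2}\prod_l(w'-u_l)^{a-k}(u_l-w'+\hbar)^k\neq0.\]
So multiplication by $e_k$ has nonzero determinant, and is injective.

Let $\xi$ be a class on $\bigcup_{l\le k}Z_l$ whose image in $\SH_v$ is zero. The self-intersection formula gives $e_k\cdot\xi|_{Z_k}=0$. Hence $\xi$ comes from $\bigcup_{l<k}Z_l$. Descending induction on $k$ proves the lemma.
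\end{proof}

\begin{theorem}\label{thm:presentation}
The map $\widetilde\calP^{\sph}\to\calA$ is an isomorphism. Hence $\widetilde\calP^{\sph}$ has the minimal presentation of Proposition \ref{prop:K}.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:K}, the two-sided ideal $K$ is generated by its components in the weights of Lemma \ref{lem:inj}. These components map to zero in $\widetilde\calP^{\sph}$, by that lemma.
\end{proof}

\begin{corollary}\label{cor:Kac}
The algebra $\widetilde\calP^{\sph}$ is free over $R$, and its reduction is $U(\fa_Q)$. The graded dimension of $(\fa_Q)_v$ is $A_v(q)/(1-q)$.
\end{corollary}
\begin{proof}
The reductions of \eqref{eq:rhoi} and \eqref{eq:rhom} give the defining relations of $\fa_Q$. So $\fa=\fa_Q$, by Theorem \ref{thm:PBW} and Proposition \ref{prop:K}. Hua's formula \cite[Theorem 4.9]{Hua} states that
\[\sum_v\sum_{\lambda\vdash v}\frac{q^{\sum_{h:i\to j}\sum_{s,s'}\min(\lambda^i_s,\lambda^j_{s'})}}{q^{\langle\lambda,\lambda\rangle}\,b_\lambda(q^{-1})}X^v=\Exp\Big(\frac1{q-1}\sum_{v\ne0}A_v(q)X^v\Big).\]
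The left side is $\Phi(q,X)$. Hence $\mathsf A_v=A_v$, by \eqref{eq:char}.
\end{proof}

\begin{remark}\label{rmk:FGL}
Consider a formal group law over a $\Q$-algebra. Extend scalars, and complete $\calF_v$ and $\SH_v$ with respect to the degree. These operations are exact. In logarithmic coordinates, the shuffle factors of \cite{YZ} for this law are $u_{ij}\zeta_{ij}$, with invertible power series $u_{ij}$. Let $U$ multiply the coefficient of each word by $\prod_{k<l}u_{i_ki_l}(z_k-z_l)$. The map to the new shuffle algebra is $\Theta\circ U$. On a product of words, $U$ is multiplicative up to a unit which is color-symmetric in the variables of each factor. So the kernel of $\Theta\circ U$ is the closed $\Lambda$-ideal generated by the $U^{-1}\rho_i$ and the $U^{-1}\rho_{ij}^{(m)}$.
\end{remark}

\section{Comparison with the Yangian}\label{sec:Yangian}
In this section we are in the setting of Example \ref{ex:Y}.

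\subsection{The essential conditions}
Fix $i\neq j$ with $a=-c_{ij}\geq1$. Write $\delta=\delta_a$ and $(C_{m,n})=(C^{ij}_{m,n})$. Let $m\geq n\geq1$, and put
\[N_1=m+n-a,\qquad N_2=a-m+n,\qquad\eta(k)=\sum_{r\geq1}(k+1-2r)_+.\]
Thus $N_1+N_2=2n$, and $\eta(k)=\lfloor k^2/4\rfloor$ for $k\ge0$. Formula \eqref{eq:delta} gives $\delta(m,n)\le\eta(N_1)$ in all cases, and
\begin{equation}\label{eq:deltaY}
\delta(m,n)=\begin{cases}n(m-a)&\text{if }N_2\le1,\\ \eta(N_1)=n(m-a)+\eta(N_2)&\text{if }N_1,N_2\geq0.\end{cases}
\end{equation}

\begin{prop}\label{prop:essential}
The condition $(C_{m,n})$ is essential if and only if $(m,n)=(a+1,1)$ or $me_i+ne_j$ is exceptional.
\end{prop}
The proof is divided into two parts.

\subsubsection{Conditions which are not essential}
We use the following observation. Let $f$ be a symmetric polynomial in at least two variables. If $f(x,\dots,x,z)$ vanishes identically in $z$, then $f$ and all its first partial derivatives vanish at $(x,\dots,x)$.

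Let $F\in\ol\SH_{me_i+ne_j}$ satisfy all the conditions other than $(C_{m,n})$. The following cases cover all pairs not listed in the proposition.

\emph{Case $N_1\le1$.} Here $\delta(m,n)=0$.

\emph{Case $n=1$, $m>a+1$.} The degree in Theorem \ref{thm:relations} is $a+1-m<0$. So $\Rel_v=0$, and the condition is not essential.

\emph{Case $n\geq2$, $N_2\le1$.} By $(C_{m,1})$ we can write
\begin{equation}\label{eq:factor}
F(x,\dots,x;w_1,\dots,w_n)=F'(x;w_1,\dots,w_n)\prod_l(x-w_l)^{m-a}.
\end{equation}
By \eqref{eq:deltaY}, this implies $(C_{m,n})$.

\emph{Case $N_1=3\le N_2$.} Here $\delta(m-1,n)=1$ and $\delta(m,n)=2$. Apply the observation to $F$, in the variables of color $i$.

\emph{Case $N_2=3\le N_1$.} Here $m\geq a$, and \eqref{eq:factor} holds again. We have $\delta(m,n-1)=(n-1)(m-a)+1$, so $F'(x;x,\dots,x,w)=0$. By the observation, $(x-y)^2$ divides $F'(x;y,\dots,y)$. This is $(C_{m,n})$, since $\delta(m,n)=n(m-a)+2$.

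\subsubsection{Conditions which are essential}
For $(m,n)=(a+1,1)$, take $F=1$. Now let $me_i+ne_j$ be exceptional. We construct a bipartite multigraph, with $m$ left and $n$ right vertices, such that:
\begin{itemize}
\item it has $\delta(m,n)-1$ edges;
\item every proper induced subgraph with $m'\ge1$ left and $n'\ge1$ right vertices has at least $\delta(m',n')$ edges.
\end{itemize}
Given such a graph, let $F$ be the symmetrization of the product of $z_k-w_l$ over its edges $(k,l)$. Then $F$ satisfies all the other conditions, whereas $F(x,\dots,x;y,\dots,y)$ is a nonzero constant times $(x-y)^{\delta(m,n)-1}$.

Let $L=\min(N_1,N_2)$, so that $2\le L\le n$ and $L\neq3$. Start from the list $L-1,L-3,\dots$ of positive integers, whose sum is $\eta(L)$. If $L$ is even, delete the last entry $1$. If $L$ is odd, replace the last two entries $4,2$ by one entry $5$. Let $\mathsf G_1$ be a union of matchings of these sizes, with edges counted with multiplicity. It has $\eta(L)-1$ edges.

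Removing $k\ge1$ vertices destroys at most $k$ edges of each matching. We have $(1-k)_+=0$ and $(5-k)_+\ge(4-k)_++(2-k)_+$. So at least $\eta(L-k)$ edges of $\mathsf G_1$ remain. If $N_1\le N_2$, then $\mathsf G_1$ is the required graph, because $\delta(m',n')\le\eta(N_1-k)$.

Suppose $N_1>N_2$, and put $c=m-a=(N_1-N_2)/2$. Label the left vertices by $\Z/m$, and the right vertices by $n$ distinct elements of $\Z/m$. Let $\mathsf G_0$ join a left and a right vertex when the sum of their labels lies in $\{1,\dots,c\}$. It has $nc$ edges, and all its degrees are at most $c$. By \eqref{eq:deltaY}, the multigraph $\mathsf G_0+\mathsf G_1$ has $\delta(m,n)-1$ edges.

Remove $k\geq1$ vertices. If $k\le N_2$, the number of remaining edges is at least
\[(n-k)c+\eta(N_2-k)=\eta(N_1-k)\geq\delta(m',n').\]
If $k>N_2$, then $m'+n'-a=N_1-k<2c$. So the maximum in the formula \eqref{eq:delta} for $\delta(m',n')$ is attained at some $t\le c$. By Lemma \ref{lem:Pollard}, at least $t(m'+n'-a-t)=\delta(m',n')$ edges of $\mathsf G_0$ remain. This completes the proof of Proposition \ref{prop:essential}.\qed

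\subsection{The kernel of $\Gamma$}

\begin{theorem}\label{thm:kernel}
A minimal set of homogeneous generators of the $\Lambda$-ideal $\ker\Gamma$ has one element in each exceptional weight, and no others. In weight $me_i+ne_j$ its degree is $(m-1)(n-1)+1-\lfloor(m+n+c_{ij})^2/4\rfloor$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:relations} and Proposition \ref{prop:essential}, $\Rel_v$ is nonzero exactly in the weights of the quadratic relations, the weights of the Serre relations, and the exceptional weights. It is cyclic in each case.

For $a=-c_{ij}=0$ the Serre relation is $\rho_{ij}$. Let $a\ge1$ and $v=(a+1)e_i+e_j$. The Serre element lies in $K$ by \cite{YZ}. This also follows from the computation of Lemma \ref{lem:rho}, with $P(z)=\prod_{c\in[a]}(z-w-c\hbar)$ and $m=a+1$. It is a nonzero element of degree zero. The relations of smaller weight are generated by quadratic relations, which have degree one. Since $\Rel_v$ is generated in degree $p_{ij}(a+1,1)-a=0$, the Serre element generates it.

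So the defining relations of $Y_\hbar^+(\fg_Q)$ generate $\Rel_v$ in all weights except the exceptional ones, and none of them has exceptional weight. The degrees are given by Theorem \ref{thm:relations} and \eqref{eq:deltaY}.
\end{proof}

\begin{theorem}\label{thm:Yangian}
If $Q$ has no multiple edges, then $Y_\hbar^+(\fg_Q)\cong\widetilde\calP^{\sph}\cong\underline{\widetilde\calP}{}^{\sph}$. This algebra is free over $\Q[\hbar]$, with reduction $U(\fa_Q)$ and with the graded rank stated in Theorem \ref{thmA}. If $Q$ has a multiple edge, then $\Gamma\otimes\Q(\hbar)$ is not injective.
\end{theorem}
\begin{proof}
Without multiple edges there are no exceptional weights, so $\Gamma$ is an isomorphism. In this case Example \ref{ex:Y} is Example \ref{ex:G} with all $t_h=0$. So Theorem \ref{thm:presentation} and Corollary \ref{cor:Kac} apply.

Suppose $a=-c_{ij}\geq2$, and let $v=ae_i+2e_j$. Since $\delta_a(a,2)=1$, the polynomial $1$ is not in $\calC_v=\calC(\fk)_v$. By Theorem \ref{thm:PBW}, for some $N$ the functional $u\mapsto\langle\pi^{-N}u,1\rangle$ is nonzero on $K_v$. No Serre relation has weight $\le v$. By Lemma \ref{lem:pairing}(4), the functional therefore descends to a $\Q[\hbar]$-linear map $Y^+_\hbar(\fg_Q)_v\to\Q[\hbar]$. It does not vanish on $\ker\Gamma$, so $\ker\Gamma$ is not a torsion $\Q[\hbar]$-module.
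\end{proof}

\appendix
\section{An inequality in cyclic groups}
For a prime modulus, the inequality below is a form of Pollard's theorem \cite{Po}, and it holds for any set $C$. We need an arbitrary modulus, with $C$ an interval. The inductive step is Pollard's, and the hypothesis on $C$ is used only in the last paragraph.

\begin{lemma}\label{lem:Pollard}
Let $A,B\subset\Z/m$, and let $C\subset\Z/m$ consist of $c$ consecutive residues. Let $e(A,B)$ be the number of pairs in $A\times B$ with sum in $C$. For every integer $t$ with $0\le t\le\min(|A|,|B|,c)$, we have
\[e(A,B)\geq t(S-t),\qquad\text{where }S=|A|+|B|+c-m.\]
\end{lemma}
\begin{proof}
We may assume $t\geq1$ and $|B|\le|A|$, and we argue by induction on $|B|$. We are free to translate $B$ and $C$ simultaneously.

Suppose some translate of $B$ meets $A$ without being contained in it. We may then assume that $k=|A\cap B|$ satisfies $0<k<|B|$. We have
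\[e(A,B)=e(A\cup B,A\cap B)+e(A\setminus B,B\setminus A).\]
If $k\geq t$, the first term is at least $t(S-t)$ by induction. Otherwise, apply the induction hypothesis to the two terms with $k$ and $t-k$ in place of $t$. Their sum is at least
\[k(S-k)+(t-k)(S-k-t)=t(S-t).\]

In the remaining case, $A$ is a union of cosets of the subgroup $\mathsf H$ generated by $B-B$. Translating, we may assume $B\subset\mathsf H$. Then $e(A,B)=|B|\,r$, where $r=|A\cap C|\geq|A|+c-m$. If $r\geq t$, the inequality $(|B|-t)(r-t)\geq0$ gives
\[|B|\,r\geq t(|B|+r-t)\geq t(S-t).\]

If $r<t$, then $A\neq\Z/m$, since $c\geq t$. Choose one coset of $\mathsf H$ inside $A$ and one outside $A$. As $C$ is an interval, the numbers of points of $C$ in these two cosets differ by at most one. So the second coset has at least $|B|-r-1$ points outside $A\cup C$. Hence $m-|A|-c+r\geq|B|-r-1$, that is, $S\le2r+1$. Therefore $t(S-t)\le r(r+1)\le r|B|$.
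\end{proof}

\end{document}
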